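# Improved smoothed bounds for FLIP: $n^{4+o(1)}$ on complete graphs and $n^{O(\log\log n)}$ on all graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the FLIP algorithm for local Max-Cut when the edge weights are independent and have densities bounded by $\phi$. On the complete graph, with high probability every execution stops within $\phi n^{4+o(1)}$ steps. The previous best bound was $O(\phi n^{7.83})$. On arbitrary graphs, every execution stops within $\phi n^{O(\log\log n)}$ steps, with high probability and in expectation. The previous best bound was $\phi n^{O(\sqrt{\log n})}$.

## 1. Introduction

Let $G=(V,E)$ be a simple graph on $n$ vertices. The edge weights $X=(X_e)_{e\in E}$ are independent, lie in $[-1,1]$, and have densities bounded by $\phi$. In particular $\phi\ge 1/2$. A configuration $\sigma\in\{\pm1\}^V$ has cut weight
$$H(\sigma)=\tfrac12\sum_{uv\in E}X_{uv}\bigl(1-\sigma(u)\sigma(v)\bigr).$$
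An *improving path* of length $\ell$ is a sequence $\sigma_0,\dots,\sigma_\ell$ in which each step flips one vertex and strictly increases $H$. Let $L(X)$ be the maximum length of an improving path. It bounds the number of steps of FLIP for every initial cut and every pivot rule.

### Previous results

For complete graphs, Angel, Bubeck, Peres and Wei [1] proved that $L(X)=O(\phi^5n^{15.1})$ with high probability. Bibak, Carlson and Chandrasekaran [2] improved this to $O(\phi n^{7.83})$.

For arbitrary graphs, Etscheid and Röglin [5] proved the bound $\phi n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [3] improved it to $\phi n^{O(\sqrt{\log n})}$.

To our knowledge, the bounds of [2] and [3] are the best known; see also the accounts in [6, 7]. Better bounds are known for graphs of logarithmic degree [4] and for graphs of small arboricity [7].

### New results

Logarithms are to base 2. Throughout, $n$ is at least a sufficiently large absolute constant.

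**Theorem 1.** If $G$ is complete, then with probability at least $1-2^{-(\log n)^{2/3}/2}$,
$$L(X)\le \phi\, n^4\, 2^{7(\log n)^{2/3}}=\phi\, n^{4+o(1)}.$$

**Theorem 2.** There is an absolute constant $C$ such that, for every graph $G$ and every $\tau\in(0,1)$,
$$\Pr\bigl[L(X)>\phi\, n^{C\log\log n}/\tau\bigr]\le\tau .$$
Consequently $L(X)\le\phi n^{O(\log\log n)}$ with probability at least $1-1/n$, and also in expectation.

We do not claim that the exponent 4 is optimal. Whether a polynomial bound holds on all graphs remains open.

### Method

Earlier proofs fix a sequence of flips, bound the probability that it gains little in terms of the rank of a matrix, and take a union bound over sequences. We keep several of their ingredients:

- pairs of consecutive flips of one vertex [5];
- minimal blocks, and vertices that flip only once [1];
- the volume of a simplex, used to exploit a bound on the total gain [2];
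- the grouping of pairs of flips by scale [3].

The main new idea is to bound the *actual number* of low-gain objects for the given weights, by induction on their size. Each inductive step needs randomness that is fresh only for the smaller objects being combined. The same edge weight can therefore be used many times in different parts of a sequence, which a rank bound does not allow. This idea appears in Lemmas 5 and 8.

Theorem 1 also uses an encoding that depends on the weights. In this encoding, linearly dependent flips cost very few bits (Lemmas 6 and 7).

Sections 3 and 4 are independent of each other.

## 2. Preliminaries

Put $h_v(\sigma)=\sum_{u:\,uv\in E}X_{uv}\sigma(u)$. Flipping $v$ changes $H$ by $\sigma(v)h_v(\sigma)$ and leaves $h_v$ unchanged.

The *gain* of a path is $H(\sigma_\ell)-H(\sigma_0)$, which is at most $n^2/2$. Hence, for $0<\gamma\le1$,
$$\text{if every improving path of length } m \text{ has gain}>\gamma,\quad\text{then } L(X)\le mn^2/\gamma. \tag{1}$$

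A *word* is a sequence $y$ of letters $(v_t,z_t)\in V\times\{\pm1\}$ in which the signs of successive occurrences of each vertex alternate. The word of a path records the vertex $v_t$ flipped at step $t$ and its old sign $z_t=\sigma_{t-1}(v_t)$.

A *factor* is a contiguous subword. We write $s(y)$ for the number of distinct vertices in $y$. A vertex is a *singleton* of $y$ if it occurs exactly once, and is *repeated* if it occurs at least twice.

An *arc* of $v$ is a pair $\alpha=(i,j)$, with $i<j$, of consecutive occurrences of $v$. We call $v$ its *owner*. A word of length $\ell$ has $\ell-s(y)$ arcs. The vector $a_\alpha\in\{0,\pm1\}^E$ vanishes on edges not at $v$, and
$$a_\alpha(vu)=z_i\sum_{i<t<j,\ v_t=u}z_t\qquad(vu\in E).$$
It depends only on the factor from $i$ to $j$. Let $\operatorname{rank}(y)$ be the dimension of the span of the arc vectors of $y$.

Suppose $y$ is the word of a path whose step $t$ gains $g_t$. Then $a_\alpha(vu)=z_i(\sigma_i(u)-\sigma_j(u))/2$, and so
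$$\langle a_\alpha,X\rangle=\tfrac12z_i\bigl(h_v(\sigma_i)-h_v(\sigma_j)\bigr)=\tfrac12(g_i+g_j).$$
Each step belongs to at most two arcs. Thus an improving path of gain at most $\gamma$ satisfies
$$\langle a_\alpha,X\rangle>0\ \text{ for every arc }\alpha,\qquad \sum_\alpha\langle a_\alpha,X\rangle\le\gamma. \tag{2}$$
In particular, all its arc vectors are nonzero.

**Lemma 3** (see [5]). If $A$ is an integer $r\times|E|$ matrix of rank $r$, then $AX$ has density at most $\phi^r$.

*Proof.* Choose $r$ columns that form a nonsingular matrix, and condition on the other weights. The chosen weights have joint density at most $\phi^r$, and the determinant has absolute value at least 1. ∎

## 3. Complete graphs

In this section $G$ is complete. Set
$$K=\lceil(\log n)^{1/3}\rceil,\qquad R=2^{K^2},\qquad \gamma=\frac1{\phi nR^6}.$$
Then $n\le R^K$ and $R=n^{o(1)}$. We show that, with high probability, every improving path of length $Kn$ has gain greater than $\gamma$.

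### 3.1 Two kinds of factors

Call a word *splittable* if each of its nonempty factors has a singleton.

A nonempty splittable word can be written $y=y'xy''$, where $x$ is the letter of a singleton $u$ and the words $y',y''$ are splittable. The arcs of $y$ are the arcs of $y'$, the arcs of $y''$, and one *crossing arc* for each vertex $v$ common to $y'$ and $y''$. Since $G$ is complete, we have:

> (∗) The crossing arc of $v$ has entry $\pm1$ at the edge $vu$. Every other arc of $y$ has entry 0 there.

**Lemma 4.** The word of an improving path of length $Kn$ has a nonempty factor $y$, of length $\ell$ and with $s=s(y)$, of one of the following types:

- **(a)** $y$ is splittable and $\ell=Ks$;
- **(b)** $\ell\le Ks$ and $\operatorname{rank}(y)\ge s$.

*Proof.* Let $\rho(y)$ be the number of repeated vertices of $y$. We first prove two claims by induction on the length, writing $y=y'xy''$ as above.

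*Claim 1. Let $y$ be splittable and let $P$ be a set of repeated vertices. Then $y$ has $|P|$ arcs whose vectors, restricted to the edges meeting $P$, are linearly independent.*

Partition $P$ into $P_0,P',P''$: the vertices that occur on both sides of $x$, only in $y'$, and only in $y''$. Take the crossing arcs of the vertices of $P_0$, together with the arcs given by induction for $(y',P')$ and $(y'',P'')$.

In a linear dependence, the crossing arcs have coefficient zero by (∗). Arcs of $y''$ vanish on edges meeting $P'$, and arcs of $y'$ vanish on edges meeting $P''$. So the remaining coefficients are zero too. This proves Claim 1. In particular, $\operatorname{rank}(y)\ge\rho(y)$.

*Claim 2. If $y$ is splittable and some vertex occurs at least three times, then $\operatorname{rank}(y)\ge\rho(y)+1$.*

By symmetry, assume that this vertex is repeated in $y'$. Let $O$ be the set of vertices common to $y'$ and $y''$, and let $k$ be the number of them that are repeated in $y'$. Let $P$ be the set of repeated vertices of $y''$ outside $O$.

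Arcs of $y'$ vanish on edges meeting $P$. So (∗) and Claim 1 for $(y'',P)$ give
$$\operatorname{rank}(y)\ge\operatorname{rank}(y')+|O|+|P|.$$
Since $\rho(y)=\rho(y')+|O|-k+|P|$, it follows that
$$\operatorname{rank}(y)-\rho(y)\ge\operatorname{rank}(y')-\rho(y')+k.$$
If our vertex lies in $O$, then $k\ge1$ and Claim 1 for $y'$ finishes the argument. Otherwise it occurs at least three times in $y'$, and induction applies. This proves Claim 2.

Now choose a shortest nonempty factor $y$ that either has no singleton or has length at least $Ks(y)$. One exists, because the whole word has the second property.

Let $y^-$ be $y$ without its last letter. It is nonempty because $K\ge2$. By minimality, every proper factor of $y$ is splittable, and $\ell-1<Ks(y^-)$. Thus $\ell\le Ks$. If $y$ has a singleton, it is of type (a).

Suppose $y$ has no singleton. Then the only singleton of $y^-$ is the vertex of the last letter of $y$. This vertex occurs exactly twice in $y$, and $\rho(y^-)=s-1$. An improving path cannot return to its start, so some vertex occurs an odd number of times in $y$. That vertex occurs at least three times in $y^-$. Claim 2 gives $\operatorname{rank}(y)\ge\operatorname{rank}(y^-)\ge s$, so $y$ is of type (b). ∎

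### 3.2 Excluding type (a)

**Lemma 5.** With probability $1-O((\log n)/R)$, no improving path of gain at most $\gamma$ has a word of type (a).

*Proof.* Fix a power of two $M\le2Kn$, and put
$$\delta=\gamma/M,\qquad \psi(x)=\frac{e^{-|x|/\delta}}{2\phi\delta},\qquad B=nMR,\qquad b_\ell=\frac{B^\ell}{(\ell+1)^2}.$$
If $Y$ has density at most $\phi$, then $\mathbb E\psi(Y)\le1$. Define
$$Z_\ell=\sum_{\substack{y\text{ splittable}\\ \text{of length }\ell}}\ \prod_{\alpha\text{ an arc of }y}\psi(\langle a_\alpha,X\rangle),\qquad Z_0=1.$$
We show that, with high probability, $Z_\ell\le b_\ell$ for all $\ell\le M$.

Let $Z^u_\ell\le Z_\ell$ be the same sum restricted to words that avoid $u$. Define the events
$$\mathcal G_\ell=\{Z_j\le b_j\text{ for all }j<\ell\},\qquad \mathcal G^u_\ell=\{Z^u_j\le b_j\text{ for all }j<\ell\}.$$
Then $\mathcal G_\ell\subseteq\mathcal G_\ell^u$. Moreover, $\mathcal G^u_\ell$ does not depend on the weights of the edges at $u$.

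For $\ell\ge1$, each word counted by $Z_\ell$ has the form $y'(u,z)y''$. Here $y'$ and $y''$ are splittable, avoid $u$, and have lengths $i$ and $j$ with $i+j=\ell-1$.

Fix $u,z,i,j$, and condition on the weights of all edges not at $u$. This fixes the factors that come from arcs of $y'$ and $y''$. The crossing arcs have values $\pm X_{vu}+\text{constant}$ for distinct vertices $v$, so the product of their factors has conditional expectation at most 1.

The total contribution of these words therefore has conditional expectation at most $Z_i^uZ_j^u$. On $\mathcal G^u_\ell$, this is at most $b_ib_j$. Hence
$$\mathbb E[Z_\ell\mathbf 1_{\mathcal G_\ell}]\le2n\sum_{i+j=\ell-1}b_ib_j=\frac{2nb_\ell}{B}\sum_{i+j=\ell-1}\Bigl(\frac1{i+1}+\frac1{j+1}\Bigr)^2\le\frac{14\,b_\ell}{MR}.$$
By Markov's inequality, $\ell$ is the first index with $Z_\ell>b_\ell$ with probability at most $14/(MR)$. Sum over $\ell\le M$ and over the $O(\log n)$ choices of $M$. With probability $1-O((\log n)/R)$, we then have $Z_\ell\le B^\ell$ for every $M$ and every $\ell\le M$.

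Assume this holds, and suppose an improving path of gain at most $\gamma$ has a word of type (a). Its length is $\ell=Ks\le Kn$, so we may choose $M$ with $\ell\le M<2\ell$. Put
$$D=\frac1{2\phi\delta}=\frac{BR^5}2 .$$
Then $D\le Kn^2R^6\le n^3\le R^{3K}$. The word has $\ell-\ell/K$ arcs. By (2), its term in $Z_\ell$ is at least
$$e^{-M}D^{\ell-\ell/K}\ge\bigl(e^{-2}DR^{-3}\bigr)^\ell=\Bigl(\frac{BR^2}{2e^2}\Bigr)^\ell>B^\ell,$$
a contradiction. ∎

### 3.3 Few vertices have a small field

Call $v$ *soft* at $\sigma$ if $|h_v(\sigma)|\le3\gamma$.

**Lemma 6.** With probability $1-O(1/n)$, the following holds for every improving path $\sigma_0,\dots,\sigma_\ell$ with $1\le\ell\le Kn$. There are at most $4^K\ell$ pairs $(v,t)$ such that $v$ occurs in the word of the path, $0\le t<\ell$, and $v$ is soft at $\sigma_t$.

*Proof.* A *segment* of size $m$ is a sequence of $m$ distinct configurations in which consecutive ones differ by one flip. Call a vertex *heavy* for a segment if it is soft at $2^K$ or more of its configurations.

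We first show that, with probability $1-O(1/n)$, every segment of size $m\le Kn$ has fewer than $2m$ heavy vertices.

If a segment has $2m$ heavy vertices, choose $m$ of them that are not flipped in the segment. A $k$-dimensional affine space projects injectively onto some $k$ coordinates, so it contains at most $2^k$ configurations. Hence each chosen $v$ is soft at $K+1$ affinely independent configurations $\omega_0,\dots,\omega_K$ of the segment. The quantities
$$\tfrac12\bigl(h_v(\omega_i)-h_v(\omega_0)\bigr),\qquad 1\le i\le K,$$
are linearly independent integer linear forms in $X$, and their values lie in $[-3\gamma,3\gamma]$.

These forms involve only edges from $v$ to flipped vertices. Different chosen vertices therefore use disjoint sets of edges. The forms are determined by the word of the segment, the vertex $v$, and $K+1$ positions. By Lemma 3, the failure probability is at most
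$$\sum_{m=1}^{Kn}\Bigl(2n\cdot n\cdot m^{K+1}(6\phi\gamma)^K\Bigr)^m.$$
The base of each term is at most $2Kn^3(6K/R^6)^K\le2Kn^3R^{-5K}\le1/n$. So the sum is $O(1/n)$.

Now assume this property, and bisect $\sigma_0,\dots,\sigma_{\ell-1}$ recursively down to single configurations. There are at most $\log\ell+2$ generations. So there are at most $2\ell(\log\ell+2)$ pairs consisting of a resulting segment and a vertex that is heavy for it.

For a fixed $v$, the maximal resulting segments for which $v$ is not heavy partition the sequence. Each of them is either the whole sequence or a half of a segment for which $v$ is heavy. Each contains fewer than $2^K$ configurations at which $v$ is soft.

At most $\ell$ vertices occur in the word. The number of pairs $(v,t)$ is therefore at most
$$2^K\bigl(\ell+4\ell(\log\ell+2)\bigr)\le4^K\ell,$$
because $\log\ell=O(K^3)$. ∎

### 3.4 Excluding type (b)

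**Lemma 7.** The probability that the conclusion of Lemma 6 holds and some improving path of gain at most $\gamma$ has a word of type (b) is $O(1/R)$.

*Proof.* Classify the positions of a word $y$ as follows.

- A position is *new* if it is the first occurrence of its vertex.
- It is *independent* if it ends an arc whose vector lies outside the span of the vectors of all arcs that end earlier.
- Otherwise it is *dependent*.

There are $s=s(y)$ new positions and $r=\operatorname{rank}(y)$ independent ones. Let $A_y$ be the matrix whose rows are, in order, the vectors of the arcs ending at independent positions. If $p$ is a prefix of $y$, then $A_p$ consists of the first $\operatorname{rank}(p)$ rows of $A_y$.

Let $p$ be a word and let $\xi$ be a real vector with at least $\operatorname{rank}(p)$ coordinates. We define a list $\mathcal L(p,\xi)$, sorted by a fixed order on $V$. A vertex $v$ that occurs in $p$ is in the list if appending the next flip of $v$ to $p$ creates an arc with vector
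$$\sum_ic_i\,(\text{row }i\text{ of }A_p),\qquad\text{where}\quad 0\le\sum_ic_i\xi_i\le\gamma.$$
The list depends only on $p$ and $\xi$.

*Encoding.* Suppose the conclusion of Lemma 6 holds. Take an improving path of gain at most $\gamma$ whose word $y$ is of type (b), and put $\xi=A_yX$. By (2), $\xi$ lies in the simplex
$$\Delta_r=\Bigl\{\xi\in\mathbb R_{\ge0}^r:\ \sum_i\xi_i\le\gamma\Bigr\},$$
which has volume $\gamma^r/r!$.

Let $t$ be a dependent position, and let $p$ be the prefix of length $t-1$. By (2), $v_t\in\mathcal L(p,\xi)$.

Every $v\in\mathcal L(p,\xi)$ is soft at $\sigma_{t-1}$. Indeed, let $i$ be its last flip in $p$. Then $|h_v(\sigma_i)|=g_i\le\gamma$, and membership in the list gives $|h_v(\sigma_i)-h_v(\sigma_{t-1})|\le2\gamma$. By Lemma 6, the lists at the dependent positions have total size at most $4^K\ell$.

The *code* of $y$ records:

1. the class of each position;
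2. the letter at each new position;
3. at each independent position, the index in $\{1,\dots,s\}$ of its vertex, in order of first appearance;
4. at each dependent position, the index of its vertex in the list.

The indices in item 4 are at most $\ell$ positive integers with sum at most $4^K\ell$. For given $\ell,s,r$, the number of possible codes is therefore at most
$$3^\ell(2n)^ss^r\binom{4^K\ell}{\ell}\le(2n)^ss^r(3e4^K)^\ell. \tag{3}$$

*Probability of one code.* The code and $\xi$ together determine $y$, letter by letter. Signs at positions that are not new are forced by alternation.

Fix a code. For each word $y$ of rank $r$, let $\Xi_y$ be the set of $\xi\in\Delta_r$ for which this decoding succeeds and returns $y$. These sets are deterministic, Borel and pairwise disjoint. If a path as above has the given code and has word $y$, then $A_yX\in\Xi_y$. By Lemma 3, the probability that some such path exists is at most
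$$\sum_y\Pr[A_yX\in\Xi_y]\le\phi^r\sum_y\operatorname{vol}(\Xi_y)\le\frac{(\phi\gamma)^r}{r!}. \tag{4}$$

*Summation.* Multiply (3) by (4). Use $s^r/r!\le e^s$, $\phi\gamma\le1$ and $s\le r\le\ell\le Ks$. The total probability is at most
$$\sum_{s\ge1}(Ks)^2\Bigl(2en\phi\gamma\,(3e4^K)^K\Bigr)^s\le\sum_{s\ge1}(Ks)^2R^{-3s}=O(1/R).$$
Here we used $n\phi\gamma=R^{-6}$ and $2e(3e4^K)^K=2e(3e)^KR^2\le R^3$. ∎

**Proof of Theorem 1.** A subpath of an improving path has gain at most that of the whole path. By Lemmas 4–7, with probability $1-O((\log n)/R)$ every improving path of length $Kn$ has gain greater than $\gamma$. Then (1) gives $L(X)\le KR^6\phi n^4$. Both stated estimates follow from $K^2=(1+o(1))(log\, n)^{2/3}$. ∎

## 4. Arbitrary graphs

Now $G$ is arbitrary. Choose $T=2^N$ with $2n\le T<4n$. The threshold $\gamma$ will be fixed at the end of Section 4.1.

### 4.1 Certificates

An *item* is a tuple $(v,z,t^-,t,t^+)\in V\times\{\pm1\}\times\{0,\dots,T+1\}^3$. It *asserts* that $v$ has sign $z$ at the times in $[t^-,t)$ and sign $-z$ at the times in $[t,t^+)$.

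A *test* is a tuple $(u,i,j,e)$, where $u\in V$, $1\le i,j\le T$, and $e$ is an edge at $u$, called the *pivot*. There are at most $n^5$ items and at most $n^5$ tests.

The *vector* of the test $(u,i,j,e)$ with respect to a set of items is defined as follows. Suppose the items assert exactly one sign $z$ for a neighbour $v$ of $u$ at time $i$, and exactly one sign $z'$ for $v$ at time $j$. Then the entry at $uv$ is $(z-z')/2$. All other entries are zero.

A *certificate* is a labelled ordered rooted tree built by three rules.

1. A leaf labelled by an item is a certificate.
2. Two certificates may be *joined* under a new root.
3. A test may be placed as a new root above a certificate $\mathcal C$. Its vector is computed from the items at the leaves of $\mathcal C$. This is allowed only if that vector is nonzero at the pivot $e$ and **the vectors of all tests in $\mathcal C$ vanish at $e$**.

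These definitions do not involve $X$. They place no restriction on tests in disjoint subtrees.

A certificate *passes* if each of its test vectors $a$ satisfies $|\langle a,X\rangle|\le\gamma$. Let $Z_{m,r}$ be the number of passing certificates with $m$ leaves and $r$ tests.

**Lemma 8.** Let $\tau\in(0,1)$ and $\theta=2\phi\gamma n^{13}/\tau$. With probability at least $1-\tau$,
$$Z_{m,r}\le(9n^5)^m(3\theta)^r\qquad\text{for all }1\le m\le5T,\ 0\le r\le T.$$

*Proof.* Fix $m$, $r\ge1$ and a test with pivot $e$. Let $\mathcal F$ be the set of passing certificates with $m$ leaves and $r-1$ tests whose test vectors all vanish at $e$. The set $\mathcal F$ does not depend on $X_e$, and $|\mathcal F|\le Z_{m,r-1}$ always.

Condition on all weights except $X_e$. If the test may be placed above a member of $\mathcal F$, its vector has entry $\pm1$ at $e$. The resulting certificate then passes with probability at most $2\phi\gamma$.

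By Markov's inequality, except with probability $\tau/n^8$, the number of passing certificates with parameters $(m,r)$ and this test at the root is at most
$$(n^8/\tau)\,2\phi\gamma\,|\mathcal F|\le(n^8/\tau)\,2\phi\gamma\,Z_{m,r-1}.$$
There are at most $5T^2n^5\le n^8$ choices of $m$, $r$ and the test. So with probability at least $1-\tau$, for all $m,r$ in the stated range,
$$Z_{m,r}\le n^5\,\mathbf 1_{(m,r)=(1,0)}+\sum_{\substack{m'+m''=m\\ r'+r''=r}}Z_{m',r'}Z_{m'',r''}+\theta Z_{m,r-1}.$$
Here $m',m''\ge1$ and $Z_{m,-1}=0$.

Let $S_{m,r}$ count the ordered rooted trees with $m$ leaves, $r$ unary nodes, and all other nodes binary. It satisfies the same recurrence with equality when $n^5$ and $\theta$ are replaced by 1. By induction, $Z_{m,r}\le S_{m,r}n^{5m}\theta^r$.

Such a tree has $2m-1+r$ nodes and is determined by its sequence of out-degrees in preorder. Hence $S_{m,r}\le3^{2m+r}$. ∎

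The second ingredient is deterministic.

**Lemma 9.** For every improving path of length $T$, there is a certificate with at most $5T$ leaves and between $T/(2000\log N)$ and $T$ tests, in which every test vector is $\pm a_\alpha$ for an arc $\alpha$ of the path.

**Proof of Theorem 2, assuming Lemma 9.** Choose $\gamma$ so that
$$3\theta=\tfrac12(9n^5)^{-10^4\log N}.$$
Then $\gamma=\tau\phi^{-1}n^{-O(\log\log n)}$ and $\gamma\le1$.

On the event of Lemma 8, $Z_{m,r}<1$ whenever $m\le5T$ and $T/(2000\log N)\le r\le T$. So no certificate with such parameters passes. By Lemma 9 and (2), every improving path of length $T$ has gain greater than $\gamma$. Now (1) gives the tail bound.

For the expectation, put $Q=\phi n^{C\log\log n}$. We have $\Pr[L(X)>t]\le Q/t$ for $t>Q$, and $L(X)\le2^n$ always. Integrating gives $\mathbb EL(X)\le(n+1)Q$. ∎

### 4.2 Proof of Lemma 9

Fix an improving path of length $T$. It has at least $T-n\ge T/2$ arcs, and fewer than $T$. Each test in our certificate will correspond to a different arc.

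Say that an arc $\alpha$ with owner $u$ *sees* a neighbour $v$ of $u$ if $a_\alpha(uv)\ne0$. By (2), every arc sees some vertex.

**Items.** The item of the flip at step $t$ is $(v_t,z_t,t^-,t,t^+)$, where $t^-$ and $t^+$ are the previous and next flips of $v_t$. If there is no such flip, we use $0$ or $T+1$ respectively. We use only these items, and all their assertions are true of $\sigma_0,\dots,\sigma_T$. This gives the following criterion.

> **(E)** Let $\alpha=(i,j)$ have owner $u$. Suppose that, for each vertex $v$ seen by $\alpha$, a set of these items contains the items of the first and last flips of $v$ between $i$ and $j$. Then the test $(u,i,j,e)$ has vector $z_ia_\alpha$ with respect to this set.

Indeed, for a seen vertex both $\sigma_i(v)$ and $\sigma_j(v)$ are asserted. For any other neighbour these two signs are equal, so the entry is zero whether or not they are asserted.

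**Pivots.** For each arc $\alpha=(i,j)$ that we use, with owner $u$, we will choose a vertex $\pi(\alpha)$ that it sees. The test of $\alpha$ is $(u,i,j,e)$ with $e=\{u,\pi(\alpha)\}$.

Given $U\subseteq V$, call $\alpha$ *live* if $u\in U$ and $\pi(\alpha)\notin U$. For a uniformly random $U$, this has probability $1/4$. An arc vector is supported on the edges at its owner, so:

> **(P)** If $\alpha$ and $\beta$ are live and $a_\beta$ is nonzero at the pivot of $\alpha$, then $\alpha$ and $\beta$ have the same owner.

**Hulls.** A dyadic interval of *level* $k$ is a set $\{(i-1)2^k+1,\dots,i2^k\}\subseteq\{1,\dots,T\}$. The *hull* $I(\alpha)$ is the smallest dyadic interval containing both ends of $\alpha$. The level of $\alpha$ is the level of its hull, which lies in $\{1,\dots,N\}$.

Call $\alpha$ *private* if it sees a vertex that is seen by no other arc with the same owner contained in $I(\alpha)$. Arcs with the same owner have disjoint interiors, so:

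> **(N)** If $\alpha=(i,j)$ is not private, every vertex that it sees also flips at a time in $I(\alpha)\setminus[i,j]$.

#### Case 1: at least $T/100$ arcs are private

For each private arc $\alpha$, let $\pi(\alpha)$ be a vertex witnessing that it is private. Choose $U$ so that at least $T/400$ private arcs are live.

Build a certificate $\mathcal C(I)$ for each dyadic interval $I$. At level 0, take the item of the single flip. At higher levels, join the certificates of the two halves. Then place above the join, one at a time, the tests of the live private arcs with hull $I$.

The vectors are correct by (E). The pivot condition holds by (P) and the choice of $\pi$. The final certificate has $T$ leaves and at least $T/400$ tests.

#### Case 2: fewer than $T/100$ arcs are private

Now the pivot of an arc may be used by shorter arcs with the same owner. We will select many arcs and arrange that these shorter arcs lie in other branches of the certificate.

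**Step 1: triples.** The hulls of the arcs of $u$ are exactly the dyadic intervals in which both halves contain a flip of $u$. Distinct arcs of $u$ have distinct hulls.

So the arcs and flips of $u$ form a binary tree. Its leaves are the flips and its internal nodes are the arcs. The two subtrees of an arc consist of the arcs and flips in the two halves of its hull. The ends of an arc are the last leaf of its left subtree and the first leaf of its right subtree.

Say that an arc has *type* 0, 1 or 2 according to how many of its children are leaves. An arc of type 2 is the only arc of its owner in its hull, so it is private. Each tree has at most as many arcs of type 0 as of type 2. Hence fewer than $T/50$ arcs are not of type 1.

The arcs of type 1 form maximal downward paths. Each path ends directly above a different arc of another type, so there are fewer than $T/50$ paths. Cutting them into groups of three gives at least
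$$\tfrac13\bigl(T/2-T/50-2T/50\bigr)>T/7$$
disjoint *triples* $(\beta_1,\beta_2,\beta_3)$ of arcs of type 1, where $\beta_1$ is a child of $\beta_2$ and $\beta_2$ is a child of $\beta_3$.

Let $k_1<k_2<k_3$ be their levels and let $x_1,x_2,x_3$ be their leaf children. Each $x_i$ is the only flip of the owner in some dyadic interval of level $k_i-1$.

If $x_1$ and $x_2$ are both left children or both right children, they are the ends of $\beta_2$. Otherwise one of them hangs on the same side as $x_3$, and that leaf and $x_3$ are the ends of $\beta_3$. In either case we obtain an arc of the triple with both ends among $x_1,x_2,x_3$. Call it the *principal arc*.

Discard the triples whose principal arc is private. At least $T/8$ triples remain.

**Step 2: bands.** Assign to each triple the power of two $w$ and the residue $d$ defined by
$$w\le k_3-k_1+1<2w,\qquad d=\lfloor k_1/w\rfloor\bmod3 .$$
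Since $2\le w\le N$, there are at most $3\log N$ pairs $(w,d)$. Fix a most frequent pair. Let $\mathcal A$ be the set of principal arcs of the triples with this pair, so $|\mathcal A|\ge T/(24\log N)$. This is the only step that loses more than a constant factor.

Partition the levels $1,\dots,N$ into *bands* by intersecting with the intervals
$$\bigl[(3i+d)w,\ (3i+d+3)w\bigr),\qquad i\in\mathbb Z.$$
For each of our triples, $k_1$ lies in the first third of such an interval and $k_3\le k_1+2w-2$. So its three levels lie in a single band.

Suppose $\alpha'\in\mathcal A$ is a proper descendant of $\alpha\in\mathcal A$ in the tree of their common owner. Their triples are disjoint downward paths, so the triple of $\alpha'$ lies entirely below that of $\alpha$. Therefore
$$k_1'\le k_3'-w+1\le k_1-w,$$
and $\alpha'$ belongs to a lower band than $\alpha$.

The descendant relation makes $\mathcal A$ a forest. Let $\mathcal A'$ be the set of its nodes that have at most one child in this forest. A forest has at least as many leaves as branching nodes, so $|\mathcal A'|\ge T/(48\log N)$.

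For a band $\{b+1,\dots,c\}$, call the dyadic intervals of level $b$ its *blocks*, and those of level $c$ its *tops*. The tops of one band are the blocks of the next. An arc $\alpha\in\mathcal A'$ in this band has two properties.

- Its ends lie in two different blocks, its *end blocks*. These contain no other flip of its owner, because $k_i-1\ge b$ for each $i$.
- Its proper descendants in $\mathcal A$, if there are any, all lie in one block, its *core block*. Indeed, they lie in the hull of its only child in the forest, and that hull has level at most $b$.

The core block contains at least two flips of the owner, so it differs from both end blocks.

**Step 3: selection.** For each $\alpha\in\mathcal A'$, let $\pi(\alpha)$ be any vertex that it sees. Choose $U$ uniformly at random. Independently, colour every block of every band red or blue uniformly at random.

*Select* $\alpha\in\mathcal A'$ if it is live, both its end blocks are red, and its core block, if it has one, is blue. This has probability at least $1/32$. Fix an outcome in which at least $T/(1536\log N)$ arcs are selected.

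**Step 4: construction.** Working upward through the bands, we build a certificate $\mathcal C(I)$ for each block or top $I$. It contains the items of all flips in $I$. Its tests are those of the selected arcs contained in $I$. At level 0 it is a single item.

Let $I$ be a top, and suppose $\mathcal C(J)$ has been built for each block $J\subseteq I$. Call a flip *extreme for $I$* if its vertex flips in at least two blocks of $I$, and it is the first or last flip of that vertex in its own block.

We use auxiliary certificates $\mathcal D(J)$. These may be empty, and empty parts of a join are omitted.

- For a block $J\subseteq I$, form $\mathcal D(J)$ by joining new leaves carrying the items of the extreme flips in $J$, together with $\mathcal C(J)$ if $J$ is red.
- For a larger dyadic interval $J\subseteq I$, form $\mathcal D(J)$ by joining the certificates $\mathcal D$ of its two halves. Then place above the join, one at a time, the tests of the selected arcs with hull $J$.
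- Form $\mathcal C(I)$ by joining $\mathcal D(I)$ with the certificates $\mathcal C(J)$ of all blue blocks $J\subseteq I$.

*The vectors are correct.* Let $\alpha=(i,j)$ be a selected arc of this band, with hull $J\subseteq I$. Let $v$ be seen by $\alpha$, and let $t$ be the first or last flip of $v$ between $i$ and $j$.

If $t$ lies in an end block, that block is red, so the item of $t$ lies below the test of $\alpha$. Otherwise the block of $t$ lies strictly between $i$ and $j$, so $t$ is the first or last flip of $v$ in that block. By (N), $v$ also flips in another block of $I$. Thus $t$ is extreme, and again its item lies below the test. Criterion (E) now applies.

*The pivot condition holds.* Suppose a test below that of $\alpha$ has a nonzero entry at the pivot of $\alpha$. By (P), it belongs to another selected arc with the same owner contained in $J$. That arc is a proper descendant of $\alpha$, so it lies in the core block. Its test is therefore part of the certificate $\mathcal C$ of the core block. But the core block is blue, so that certificate is not part of $\mathcal D(J)$. This is a contradiction.

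*There are at most $5T$ leaves.* We start with $T$ leaves, and add one for each top and each flip that is extreme for it. Suppose a vertex flips in $q\ge2$ blocks of a top $I$. It has at most $2q\le4(q-1)$ extreme flips for $I$. It also has exactly $q-1$ arcs inside $I$ that join different blocks.

Each arc is counted in this way for only one top: the top that contains it, in the band of its level. So at most $4T$ leaves are added.

The certificate $\mathcal C(\{1,\dots,T\})$ has all the required properties. This proves Lemma 9 and completes the proof of Theorem 2. ∎
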